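\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\Y}{\mathcal Y}
\newcommand{\E}{\mathcal E}
\newcommand{\Adm}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\tmu}{\tilde\mu}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title[Wave controllability for Lipschitz metrics]{Measure propagation along Filippov geodesics and wave controllability for Lipschitz metrics}
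\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Burq, Dehman and Le Rousseau proved that the geometric control condition implies the exact controllability of waves on a compact manifold if the coefficients are $C^1$, or Lipschitz and sufficiently close to such coefficients. We study Lipschitz coefficients with no smallness assumption, geodesics being understood in the sense of Filippov. On a closed surface, geometric control in time $T$ implies exact controllability in time $T$ for every Lipschitz metric and every Lipschitz density. In any dimension, the same holds for a class of coefficients that includes those whose gradients are continuous off a set of zero two-dimensional Hausdorff measure, and those that are piecewise $C^1$. Both results are stable under small Lipschitz perturbations. Some restriction is needed in every dimension $d\geq3$: the implication fails on the flat torus for a Lipschitz density that is smooth off a two-dimensional subtorus.
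\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the works of Rauch and Taylor \cite{RT} and of Bardos, Lebeau and Rauch \cite{BLR}, it has been known that waves can be observed and controlled from an open set that every ray reaches in the allotted time. This is the geometric control condition. Its statement involves one derivative of the metric, whereas the original proofs required smooth coefficients. Burq \cite{Burq} lowered the requirement to $C^2$. Burq, Dehman and Le Rousseau then reached $C^1$, first on closed manifolds \cite{BDLR} and later in the presence of a boundary \cite{BDLR1,BDLR2}. They also covered Lipschitz coefficients in a small neighborhood of $C^1$ coefficients for which the condition holds. To our knowledge, this is the lowest regularity at which geometric control has been shown to suffice in dimension $d\geq2$.

Other results below $C^1$ use additional structure. In one dimension, sidewise energy estimates give observability down to the Zygmund class \cite{FZ}, and observability fails for some H\"older coefficients \cite{CZ}. In higher dimension, multiplier conditions allow continuous or even discontinuous coefficients \cite{DE,EIMO}, but they are much more restrictive than geometric control. Galkowski and Wunsch \cite{GW} propagate defect measures for rough potentials that are conormal to a hypersurface.

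Here we ask whether geometric control suffices for arbitrary Lipschitz coefficients. The condition can be stated with Filippov's solutions of Hamilton's equations. The answer depends on the dimension: it is positive if $d\leq2$ and negative for every $d\geq3$. We also give a positive result in all dimensions, which contains the controllability theorems of \cite{BDLR}.

The new difficulty is that a Lipschitz coefficient may oscillate with amplitude $h$ at the wavelength $h$. As in Bragg diffraction, this transfers energy between distant directions at a rate of order one, and the transport equation of \cite{BDLR} no longer holds. For a fixed coefficient, such oscillations occupy a set of small measure. In the plane, a result of Alberti, Cs\"ornyei and Preiss \cite{ACP} covers such a set by two families of thin stripes. We deduce that two transversal waves cannot both concentrate there, so that only backscattering survives. We handle backscattering by a microlocal form of the sidewise method, in which one moves along a geodesic and lets time run in either direction. In dimension three there is room to stack planar diffracting layers, and these can trap waves.

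The scheme of the proof (contradiction, transport equation, propagation of the support by positivity) is that of \cite{Burq,BDLR}. The dyadic reduction goes back to Lebeau \cite{Lebeau}, and the treatment of low frequencies to \cite{BLR}.

\subsection{Outline}
The remainder of this section contains the definitions and the statements. Section~\ref{s:geom} collects geometric facts and commutator bounds. In Section~\ref{s:meas} we rule out transversal scattering and derive a transport equation. Section~\ref{s:supp} is devoted to the propagation of the support, and Section~\ref{s:control} to controllability. The counterexamples are built in Section~\ref{s:counter}, which does not use the measure analysis.

\subsection{Setting and well-posedness}
Let $\M$ be a smooth compact connected manifold of dimension $d$ without boundary, and let $\LL=\R\times\M$. We denote by $\Y(\M)$ the set of pairs $(\kappa,g)$ formed by a positive Lipschitz function and a Lipschitz Riemannian metric, with the $W^{1,\infty}$ distance. Repeated indices are summed. In a chart we set $\rho=\kappa(\det g)^{1/2}$ and
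\[
A=\rho^{-1}\pa_i(\rho g^{ij}\pa_j\,\cdot\,),\qquad P=\pa_t^2-A+1 .
\]
The operator $A$, with domain $H^2(\M)$, is selfadjoint and nonpositive on $L^2(\M,\rho\,dx)$. We put $\Lambda=(1-A)^{1/2}$. For data $(u^0,u^1)\in H^1\times L^2$, the equation $Pu=0$ has a unique finite energy solution, and its energy
\[
\E(u)=\tfrac12\big(\|\Lambda u(t)\|_{L^2}^2+\|\pa_tu(t)\|_{L^2}^2\big)
\]
is constant.

\subsection{Exact controllability and observability}
Let $\omega\subset\M$ be open and nonempty, and let $T>0$. \emph{Exact controllability} from $\omega$ in time $T$ means that any data in $H^1\times L^2$ can be driven to rest at time $T$ by a source term in $L^2((0,T)\times\omega)$. By duality (see \cite[Proposition~1.6]{BDLR}), it is equivalent to \emph{observability}, that is, to the existence of $C_{\rm obs}$ such that
\begin{equation}\label{obs}
\E(u)\leq C_{\rm obs}\|\pa_tu\|^2_{L^2((0,T)\times\omega)}\qquad\text{whenever }Pu=0 .
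\end{equation}

\subsection{Main results}
In a chart, let $\Gamma(x)$ be the intersection over $r>0$ of the closed convex hulls of the essential ranges of the array $(\pa_lg^{ij})$ on $B(x,r)$. Set
\[
\mathcal D(x,\xi)=\big\{(\gamma_l^{ij}\xi_i\xi_j)_{1\leq l\leq d};\ \gamma\in\Gamma(x)\big\},\qquad (\xi^\sharp)^i=g^{ij}(x)\xi_j .
\]

\begin{definition}[geometric control condition]\label{d:gcc}
A \emph{Filippov geodesic} is the projection on $\M$ of a Lipschitz curve $(x(s),\xi(s))$ in $T^*\M$ such that $|\xi|_x=1$ and, for almost every $s$,
\[
\dot x=\xi^\sharp,\qquad \dot\xi\in-\tfrac12\mathcal D(x,\xi).
\]
The pair $(\omega,T)$ fulfills the \emph{geometric control condition} if every Filippov geodesic defined on $[0,T]$ lies in $\omega$ for some $s\in(0,T)$.
\end{definition}

The condition does not involve $\kappa$. If $g$ is $C^1$, it is exactly the condition of \cite{BDLR}.

For $b\in L^\infty(\R^d)$ and $B=B(x,r)$, we set
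\[
\osc(b;x,r)=|B|^{-2}\iint_{B\times B}|b(x')-b(x'')|\,dx'dx'',\qquad
E_b(r,\eps)=\{x;\ \osc(b;x,r)>\eps\}.
\]
The content $\HH^2_\infty(E)$ is the infimum of $\sum r_i^2$ over all coverings of $E$ by balls of radii $r_i$.

\begin{definition}[admissible coefficients]\label{d:adm}
Let $\Adm$ be the closed subspace of $L^\infty(\M)$ spanned by the functions $b$ that are compactly supported in some chart and are, in that chart, of one of the following types:
\begin{enumerate}
\item[(a)] $\HH^2_\infty(E_b(r,\eps))\to0$ as $r\to0$, for every $\eps>0$;
\item[(b)] $b(x)=c(x)\beta(x_d)$, with $c\in C^0_c$ and $\beta\in L^\infty(\R)$.
\end{enumerate}
A pair $(\kappa,g)\in\Y(\M)$ is \emph{admissible} if $X\kappa$ and $X(g(Y,Z))$ lie in $\Adm$ for all smooth vector fields $X,Y,Z$.
\end{definition}

\begin{proposition}\label{p:ex}
A pair $(\kappa,g)\in\Y(\M)$ is admissible in each of these cases:
\begin{enumerate}
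\item $d\leq2$;
\item its first derivatives have vanishing mean oscillation, for instance if it is $C^1$;
\item its first derivatives have representatives whose points of discontinuity form a set of zero two-dimensional Hausdorff measure;
\item $d\geq3$ and it belongs to $W^{2,d-2}$;
\item it is $C^1$ off a smooth closed hypersurface, and up to each side of it.
\end{enumerate}
\end{proposition}

\subsubsection{Measure support}
Fix $(\kappa^0,g^0)\in\Y(\M)$. Let $h_n\to0^+$, and let $(\kappa_n,g_n)\to(\kappa^0,g^0)$ in $\Y(\M)$. With $\Lambda_n$ and the $L^2$ norm associated with $(\kappa_n,g_n)$, consider waves
\begin{equation}\label{seq}
w_n(t)=e^{it\Lambda_n}w_n^0,\qquad \|w^0_n\|_{L^2}=1,\qquad w_n^0=\mathbf 1_{[1/2,2]}(h_n\Lambda_n)w_n^0 .
\end{equation}
Let $\mu$ be a semiclassical measure of $(w_n)$ on $T^*\LL$ (see Section~\ref{ss:sc}).

\begin{theorem}\label{t:supp}
Assume that $(\kappa^0,g^0)$ is admissible, and let $S\subset\LL$ be the projection of $\supp\mu$. For each $(t_0,x_0)\in S$ there are a Filippov geodesic $x:\R\to\M$ of $g^0$ and a $1$-Lipschitz function $t:\R\to\R$ such that $(t(0),x(0))=(t_0,x_0)$ and $(t(s),x(s))\in S$ for all $s$.
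\end{theorem}

The function $t$ need not be monotone. This accounts for backscattering, and it costs nothing in the control time.

\subsubsection{Exact controllability results}

\begin{theorem}[Exact controllability -- surfaces]\label{t:surf}
Let $d\leq2$ and let $(\kappa,g)$ be any Lipschitz pair. If $(\omega,T)$ fulfills the geometric control condition, then the wave equation is exactly controllable from $\omega$ in time $T$.
\end{theorem}

By Proposition~\ref{p:ex}, this is a special case of our main theorem.

\begin{theorem}[Exact controllability -- any dimension]\label{t:main}
Let $(\kappa^0,g^0)\in\Y(\M)$ be admissible, and let $(\omega,T)$ fulfill the geometric control condition for $g^0$. There exist $\eps>0$ and $C_{\rm obs}>0$ such that \eqref{obs} holds for every $(\kappa,g)\in\Y(\M)$, admissible or not, at distance at most $\eps$ from $(\kappa^0,g^0)$. The corresponding wave equations are exactly controllable from $\omega$ in time $T$.
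\end{theorem}

Theorems~1.11 and~1.12 of \cite{BDLR} are the case where $(\kappa^0,g^0)$ is $C^1$.

\subsubsection{Counterexamples}
The admissibility assumption cannot be dropped. We write $\T^d=(\R/4\Z)^d$.

\begin{theorem}[Lack of observability -- $d\geq3$]\label{t:counter}
Let $d\geq3$. There exist $(\kappa,g)\in\Y(\T^d)$, an open set $\omega$ and $T_0>0$ such that
\begin{enumerate}
\item $\kappa$ and $g$ are differentiable everywhere, and smooth off $\T^2\times\{0\}$;
\item $(\omega,T_0)$ fulfills the geometric control condition;
\item \eqref{obs} fails for every $T>0$.
\end{enumerate}
One can take $g$ to be the flat metric. Alternatively, one can take $\kappa=1$.
\end{theorem}

When $g$ is flat the geodesics are straight lines, so the failure does not come from our choice of a notion of geodesic. The theorem also shows that, for controllability, ``zero measure'' in Proposition~\ref{p:ex}(3) cannot be replaced by ``finite measure''. Next, even on surfaces, the Lipschitz distance in Theorem~\ref{t:main} cannot be replaced by a H\"older distance together with a Lipschitz bound.

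\begin{proposition}\label{p:nonunif}
On the flat torus $\T^2$ there exist $(\omega,T_0)$ fulfilling the geometric control condition and smooth densities $\kappa_n$, bounded in $W^{1,\infty}$ and converging to $1$ in $C^{0,\alpha}$ for all $\alpha<1$, such that for every $T>0$ no constant in \eqref{obs} is valid for all $n$.
\end{proposition}

\subsubsection{Comparison with other counterexamples and open questions}
Placing faster and faster oscillations in shrinking regions is the device of Castro and Zuazua \cite{CZ}, whose one-dimensional coefficients are necessarily not Lipschitz. Liao, L\"u and Zhang \cite{LLZ} recently showed that a smooth time-dependent potential can destroy observability under geometric control. Their obstruction is a failure of unique continuation. Ours occurs at high frequency, with coefficients independent of time.

We do not treat manifolds with boundary. We also make no claim that the condition of Definition~\ref{d:gcc} is necessary, a question raised in \cite{BDLR1} for $C^1$ metrics.

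\section{Geometric aspects and operators}\label{s:geom}

\subsection{Filippov geodesics}
The inclusion in Definition~\ref{d:gcc} is the Filippov regularization \cite{Fil} of the locally bounded Hamiltonian vector field of $|\xi|_x^2/2$. It is therefore independent of the chart. Its Lagrangian counterpart is studied in \cite{St,LLS}. The set $\mathcal D(x,\xi)$ is even and homogeneous of degree two in $\xi$.

We call a set-valued map $\F$ \emph{regular} if it is locally bounded and has a closed graph and nonempty convex values. The map $\mathcal D$ is regular. We shall use the convergence theorem for differential inclusions \cite[Section~1.4]{AC} in the following form. If $\F$ is regular, if uniformly Lipschitz curves $z_j$ converge uniformly to $z$, and if the distance from $(z_j,\dot z_j)$ to the graph of $\F$ tends to $0$ almost everywhere, then $\dot z\in\F(z)$ almost everywhere. In particular, a locally uniform limit of Filippov geodesics is a Filippov geodesic.

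\subsection{Admissible coefficients}
The space $\Adm$ contains $C^0(\M)$ and is stable under multiplication by continuous functions. Hence, for an admissible pair, $\pa_l\rho$ and $\pa_lg^{ij}$ lie locally in $\Adm$ in every chart. Property (a) is invariant under linear changes of coordinates, since the oscillation on a set is controlled by that on a larger set of comparable measure.

\begin{proof}[Proof of Proposition~\ref{p:ex}]
Let $b$ be a first derivative of a coefficient, multiplied by a cutoff in a chart. For any $b\in L^1(\R^d)$ one has
\begin{equation}\label{leb}
\eps\,|E_b(r,\eps)|\leq\int\osc(b;x,r)\,dx\leq\sup_{|e|\leq2r}\|b(\cdot+e)-b\|_{L^1}\to0\quad\text{as }r\to0 .
\end{equation}
This gives (1), since $\HH^2_\infty$ is bounded by a multiple of Lebesgue measure if $d\leq2$. In case (2), $E_b(r,\eps)$ is empty for small $r$. In case (3), the points where the pointwise oscillation of $b$ is at least $\eps$ form a compact $\HH^2$-null set. This set has open neighborhoods of arbitrarily small content, and each of them contains $E_b(r,\eps)$ for small $r$.

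In case (4), take a maximal disjoint family of $N$ balls of radius $r$ centered in $E_b(r,\eps)$, and let $U$ be their union. The doubled balls cover $E_b(r,\eps)$. The Poincar\'e inequality gives $Nr^2\leq C_\eps\int_U|\nabla b|^{d-2}$. Thus $|U|=O(r^{d-2})$ tends to $0$, and so does $Nr^2$. In case (5), in a suitable chart, $b=c_1+c_2\mathbf 1_{x_d>0}$ with $c_1,c_2$ continuous.
\end{proof}

\subsection{Stripes in the plane}
The next lemma is a smoothed form of the covering theorem of \cite{ACP}, whose argument we follow.

\begin{lemma}\label{l:stripes}
Given $N$ squares of the grid $r\Z^2$, there exist $\Phi^1,\Phi^2\in C^\infty(\R^2)$ such that
\[
|\Phi^i|\leq4r\sqrt N,\quad|\nabla^2\Phi^i|\leq C/r,\quad
|\pa_2\Phi^1|\leq\pa_1\Phi^1\leq1,\quad|\pa_1\Phi^2|\leq\pa_2\Phi^2\leq1,
\]
and $\pa_1\Phi^1+\pa_2\Phi^2\geq1$ on the squares. The constant $C$ is absolute.
\end{lemma}

\begin{proof}
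Order the centers by $x\preceq x'$ if $|x_2'-x_2|\leq x_1'-x_1$. Remove chains with more than $\sqrt N$ elements as long as this is possible. At most $\sqrt N$ chains are removed. Sorting the remaining points by the length of the longest chain ending there splits them into at most $\sqrt N$ antichains. Each chain lies on a $1$-Lipschitz graph $x_2=\gamma(x_1)$, and each antichain on a $1$-Lipschitz graph $x_1=\gamma(x_2)$.

Let $\gamma_1,\gamma_2,\dots$ describe the graphs of the first kind. The stripes $|x_2-\gamma_i(x_1)|\leq4r$ cover the $r$-neighborhoods of the corresponding squares. After a pointwise rearrangement, which preserves the Lipschitz constant, we have $\gamma_1\leq\gamma_2\leq\cdots$. Set $\tilde\gamma_1=\gamma_1$ and $\tilde\gamma_{i+1}=\max(\gamma_{i+1},\tilde\gamma_i+8r)$. The stripes around the $\tilde\gamma_i$ have disjoint interiors. By induction, the first $i$ of them cover $\{\gamma_i-4r\leq x_2\leq\tilde\gamma_i+4r\}$. Their union $\Sigma$ thus contains the original stripes. The function
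\[
\Phi=\sum_i\max\big(-4r,\min(4r,x_2-\tilde\gamma_i(x_1))\big)
\]
satisfies $|\pa_1\Phi|\leq\pa_2\Phi=\mathbf 1_\Sigma$ almost everywhere. We obtain $\Phi^2$ by mollifying $\Phi$ at scale $r$. The graphs of the second kind give $\Phi^1$ in the same way.
\end{proof}

\subsection{Operators in local charts}
We write $y=(t,x)$, $\eta=(\tau,\xi)$ and $D=-i\pa_y$. The indices $\alpha,\beta$ run from $0$ to $d$. Set
\[
G^{00}=-\rho,\quad G^{0j}=G^{j0}=0,\quad G^{ij}=\rho g^{ij},\qquad Q=hD_\alpha G^{\alpha\beta}hD_\beta .
\]
The equation $Pw=0$ reads $Qw=-h^2\rho w$. We extend $G$ to $\R^d$ by means of a cutoff equal to $1$ on the region under study. For $\chi\in C_c^\infty(\R^{1+d})$ and $c$ Lipschitz, Schur's test gives
\begin{equation}\label{schur}
\|[c,\chi(hD)]\|_{L^2\to L^2}\leq C_\chi h\|\nabla c\|_{L^\infty}.
\end{equation}
Since $hD_\alpha[c,\chi(hD)]=[c,(\eta_\alpha\chi)(hD)]-ih(\pa_\alpha c)\chi(hD)$, we also have
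\begin{equation}\label{schur2}
\|[Q,\chi(hD)]u\|_{L^2}\leq Ch\|hDu\|_{L^2}.
\end{equation}

\section{Semiclassical measures and propagation properties}\label{s:meas}

In this section $(w_n)$ is as in \eqref{seq} and $h=h_n$. The objects $\rho$, $G$, $g^{ij}$, $\xi^\sharp$, $|\xi|_x$ and $\mathcal D$ refer to $(\kappa^0,g^0)$, while $G_n$ and $Q_n$ refer to $(\kappa_n,g_n)$.

\subsection{Semiclassical measures}\label{ss:sc}
We use the standard calculus for symbols in $C_c^\infty(T^*\LL)$; see \cite{Zw}. After extraction of a subsequence, there is a nonnegative Radon measure $\mu$ such that
\begin{equation}\label{mu}
(\Op_h(\varphi)w_n,\Op_h(\psi)w_n)_{L^2(\rho\,dy)}\to\int\varphi\bar\psi\,d\mu,\qquad\varphi,\psi\in C^\infty_c(T^*\LL).
\end{equation}
Elliptic $H^2$ regularity holds uniformly for our Lipschitz coefficients. Hence, for $f\in C_c^\infty$ supported in a chart, $(hD)^\gamma(fw_n)$ is bounded in $L^2$ for $|\gamma|\leq2$. No mass escapes to infinite frequencies, and so
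\begin{equation}\label{mass}
\int f|w_n|^2\rho\,dy\to\int f\,d\mu,\qquad f\in C_c^0(\LL).
\end{equation}
In a chart, $Q_n(fw_n)=O(h)$ in $L^2$, and \eqref{schur2} yields
\begin{equation}\label{quasi}
Q_n\chi(hD)(fw_n)=O(h)\quad\text{in }L^2,\qquad\chi\in C^\infty_c(\R^{1+d}).
\end{equation}
Pair $Q_n(fw_n)$ with $\chi(hD)(fw_n)$, integrate by parts once, and approximate $G$ uniformly by smooth functions. This gives $G^{\alpha\beta}\eta_\alpha\eta_\beta\,\mu=0$. With the spectral localization in \eqref{seq}, we find
\begin{equation}\label{char}
\supp\mu\subset\{1/2\leq\tau=|\xi|_x\leq2\}.
\end{equation}
Combined with the bound on second derivatives, this shows that
\begin{equation}\label{loc}
(1-\chi(hD))(hD)^\gamma(fw_n)\to0\quad\text{in }L^2,\qquad|\gamma|\leq1,
\end{equation}
if $\chi=1$ on a large enough ball.

\subsection{Operators associated with bounded coefficients}
To avoid repeated extractions, limits in $n$ are from now on taken along a fixed free ultrafilter. Let $b=(b_n)$ be a bounded sequence in $L^\infty(\M)$, possibly constant. By \eqref{mu} and the Cauchy--Schwarz inequality, the formula
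\[
(K_b\varphi,\psi)_{L^2(\mu)}=\lim\,(b_n\Op_h(\varphi)w_n,\Op_h(\psi)w_n)_{L^2(\rho\,dy)}
\]
defines an operator $K_b$ on $L^2(\mu)$, of norm at most $\limsup\|b_n\|_{L^\infty}$. It depends linearly on $b$. One has $K_1=I$, and $K_b\geq0$ if $b_n\geq0$.

Multiplication by $b_n$ commutes with functions of $y$ and with functions of $hD_t$. The symbolic calculus and a density argument give two consequences:
\begin{enumerate}
\item[(K1)] $K_{cb}=cK_b$ for $c\in C^0(\M)$;
\item[(K2)] $K_b$ commutes with multiplication by bounded Borel functions of $(y,\tau)$.
\end{enumerate}
Thus $K_b$ is local, and it makes sense above a chart for sequences defined in that chart. There we use the inner product $(\cdot,\cdot)$ of $L^2(dy)$ and the inner product $\langle\cdot,\cdot\rangle$ of $L^2(\tmu)$, with $\tmu=\rho^{-1}\mu$. We then have
\begin{equation}\label{Kloc}
\big(b_n\chi_1(hD)(f_1w_n),\chi_2(hD)(f_2w_n)\big)\to\langle K_b(f_1\chi_1),f_2\chi_2\rangle .
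\end{equation}
If $h\|\nabla b_n\|_{L^\infty}\to0$, then \eqref{schur} shows that $K_b$ also commutes with functions of $\eta$. An operator on $L^2(\mu)$ that commutes with all multiplications is itself a multiplication. Hence:
\begin{enumerate}
\item[(K3)] if $h\|\nabla b_n\|_{L^\infty}\to0$, then $K_b$ is the multiplication by a bounded function.
\end{enumerate}

The following lemma says that a wave carries little mass in thin stripes that it crosses.

\begin{lemma}\label{l:flux}
In a chart, let $u_n=\chi(hD)(fw_n)$, and let $\ell_1,\ell_2$ be constant covectors such that $\ell_j(\xi^\sharp)>0$ on $\supp(f\chi)$. Let $\Phi_n\in C^\infty(\R^d;\R)$ satisfy
\[
\|\Phi_n\|_{L^\infty}\to0,\qquad d\Phi_n=m_n^1\ell_1+m_n^2\ell_2,\qquad0\leq m_n^j\leq C,\qquad h\|\nabla m_n^j\|_{L^\infty}\to0 .
\]
Then $\int(m_n^1+m_n^2)|u_n|^2dy\to0$.
\end{lemma}

\begin{proof}
An integration by parts and \eqref{quasi} give
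\[
\operatorname{Re}(G_n^{ij}\pa_i\Phi_n\,hD_ju_n,u_n)=h^{-1}\operatorname{Im}(Q_nu_n,\Phi_nu_n)=O(\|\Phi_n\|_{L^\infty}).
\]
By (K3), $K_{m^j}$ is the multiplication by a function $k_j\geq0$. In the limit we obtain $\sum_j\int k_j\,\ell_j(\xi^\sharp)|f\chi|^2d\mu=0$. Hence $k_jf\chi=0$ almost everywhere, and \eqref{Kloc} concludes the proof.
\end{proof}

\subsection{Absence of transversal scattering}
Set $\iota(y,\tau,\xi)=(y,\tau,-\xi)$. We call $\varphi$ \emph{even} if $\varphi\circ\iota=\varphi$.

\begin{proposition}\label{p:key}
If $b\in\Adm$, then $K_b$ commutes with multiplication by every bounded even Borel function.
\end{proposition}

\begin{proof}
\emph{Step 1: reductions.} By linearity, continuity and (K1), we may work in a chart and assume either that $b$ is of type (a), or that $b=\beta(x_d)$ with $\beta$ compactly supported. It suffices to prove the following claim: any $z_1,z_2\in\supp\mu$ with $z_2\notin\{z_1,\iota z_1\}$ have neighborhoods $V_1,V_2$ such that $\mathbf 1_{V_2}K_b\mathbf 1_{V_1}=0$. Indeed, let $E$ be an $\iota$-invariant Borel set. A finite covering then gives $\mathbf 1_{C_2}K_b\mathbf 1_{C_1}=0$ for all compact sets $C_1\subset E\cap\supp\mu$ and $C_2\subset\supp\mu\setminus E$. By inner regularity, and by the same argument for the complement of $E$, the operator $K_b$ commutes with $\mathbf 1_E$.

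By (K2) we may assume $z_j=(t_0,x_0,\tau_0,\xi^j)$. By \eqref{char}, $\xi^1$ and $\xi^2$ have the same nonzero length, so they are linearly independent. Let $v^j=(\xi^j)^\sharp$. We take for $V_1,V_2$ small disjoint product neighborhoods, and we set $u_j=\chi_j(hD)(f_jw_n)$ with $f_j\chi_j$ supported in $V_j$. Such products span a dense subspace of $L^2(V_j,\mu)$. By \eqref{Kloc}, we have to show that $(bu_1,u_2)\to0$.

\emph{Step 2: good cubes.} Let $R=R_n\to\infty$ be such that $r=Rh\to0$. This sequence is chosen in Steps 3 and 4. Set
\[
E_n=E_b\big((1+\sqrt d)r,R^{-d-1}\big).
\]
Call a cube of the grid $r\Z^d$ \emph{bad} if it is contained in $E_n$, and \emph{good} otherwise. Let $\mathcal B_n$ be the union of the bad cubes, and let $b_n^\flat$ be a mollification of $b$ at scale $r$. As $h|\nabla b^\flat_n|\leq C/R$, property (K3) gives $(b_n^\flat u_1,u_2)\to0$.

Let $c_n$ be equal to $|b-b_n^\flat|$ on the good cubes and to $0$ elsewhere. Its integral over any cube is at most $Cr^dR^{-d-1}=Ch^d/R$. The spatial frequencies of $u_j$ are $O(1/h)$. Hence $|u_j|^2\leq\Theta_h*_x|u_j|^2$, where $\Theta_h(x)=Ch^{-d}(1+|x|/h)^{-d-1}$. Since $r\geq h$, summing over the cubes gives $\|c_n*\Theta_h\|_{L^\infty}\leq C/R$. Thus $\int c_n|u_j|^2dy\leq C/R$. It only remains to prove that
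\begin{equation}\label{bad}
\int_{\R\times\mathcal B_n}|u_1||u_2|\,dy\to0 .
\end{equation}

\emph{Step 3: type (a).} We choose the linear coordinates, before applying Step 2, so that $v^1=e_1$ and $v^2=e_2$. For fixed $R$, the content of $E_n$ tends to $0$. By a diagonal argument, this remains true if $R_n\to\infty$ slowly enough. The bad cubes project on the $(x_1,x_2)$-plane onto $N$ squares, with
\[
Nr^2\leq\pi\HH^2_\infty(E_n)\to0 .
\]
Let $\Phi^1,\Phi^2$ be given by Lemma~\ref{l:stripes}, and view them as functions on $\R^d$. They tend to $0$ uniformly, and $h|\nabla^2\Phi^j|\leq C/R$. We have
\[
d\Phi^1=\tfrac12(\pa_1\Phi^1+\pa_2\Phi^1)(dx_1+dx_2)+\tfrac12(\pa_1\Phi^1-\pa_2\Phi^1)(dx_1-dx_2).
\]
Both coefficients are nonnegative, and $dx_1\pm dx_2$ are positive on $\xi^\sharp$ in $V_1$ if $V_1$ is small. Lemma~\ref{l:flux} gives $\int\pa_1\Phi^1|u_1|^2\to0$, and likewise $\int\pa_2\Phi^2|u_2|^2\to0$. Since $\pa_1\Phi^1+\pa_2\Phi^2\geq1$ on $\mathcal B_n$, the Cauchy--Schwarz inequality yields \eqref{bad}.

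\emph{Step 4: $b=\beta(x_d)$.} If $\xi^1$ and $\xi^2$ differ in one of their first $d-1$ components, then $(bu_1,u_2)=0$ for small $V_1,V_2$, by Plancherel's formula in these variables. Otherwise $\xi^1-\xi^2=s\,dx_d$ with $s\neq0$. Then
\[
0=|\xi^1|^2_{x_0}-|\xi^2|^2_{x_0}=s(v^1_d+v^2_d),\qquad v^1_d-v^2_d=s\,g^{dd}(x_0)\neq0,
\]
so that $v^1_d\neq0$. One has $\osc(b;x,r)\leq C\osc(\beta;x_d,r)$. By \eqref{leb} for $\beta$ and a diagonal argument, we can choose $R_n$ so that the bad cubes project on the $x_d$-axis onto $N$ grid intervals with $Nr\to0$. Let $m_n(x_d)$ be the mollification at scale $r$ of the indicator function of the $r$-neighborhood of these intervals. Apply Lemma~\ref{l:flux} with $\ell_1=\ell_2=\pm dx_d$ and $\Phi_n=\pm\int_{-\infty}^{x_d}m_n$, the sign being that of $v^1_d$. We obtain $\int m_n|u_1|^2\to0$. As $m_n=1$ on $\mathcal B_n$, \eqref{bad} follows.
\end{proof}

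Thus $K_b$ couples a direction only with itself and with the opposite one. We make this precise with the symmetrized measure $\nu=\mu+\iota_*\mu$.

\begin{lemma}\label{l:struct}
Let $b\in\Adm$. Above a chart there are $k_b\in L^\infty(\mu)$ and a complex Radon measure $\sigma_b$, with $|\sigma_b|\leq C\nu$ locally, such that
\begin{equation}\label{struct}
\langle K_b\varphi,\psi\rangle=\int k_b\,\varphi\bar\psi\,d\tmu+\int\varphi\,(\bar\psi\circ\iota)\,d\sigma_b
\end{equation}
for bounded Borel functions $\varphi,\psi$ with compact support. The function $k_b$ is linear in $b$. It is nonnegative where $b$ is, in the sense that $k_b\geq0$ above any open set on which $b\geq0$. Moreover $k_1=1$, and $k_{cb}=ck_b$ for $c$ continuous.
\end{lemma}

\begin{proof}
Split $\{\xi\neq0\}$ into $Z_+$ and $Z_-=\iota Z_+$ according to the sign of the first nonzero component of $\xi$. For a relatively compact Borel set $E$ contained in $Z_+$ or in $Z_-$, put
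\[
\lambda(E)=\langle K_b\mathbf 1_E,\mathbf 1_E\rangle,\qquad\sigma_b(E)=\langle K_b\mathbf 1_E,\mathbf 1_{\iota E}\rangle .
\]
For two such sets $E,E'$, the operator $K_b$ commutes with $\mathbf 1_{E\cup\iota E}$ and $\mathbf 1_{E'\cup\iota E'}$. Therefore
\[
\langle K_b\mathbf 1_E,\mathbf 1_{E'}\rangle=\lambda(E\cap E')+\sigma_b(E\cap\iota E').
\]
It follows that $\lambda$ and $\sigma_b$ are additive. They are bounded by $\|K_b\|\tmu(E)$ and $\|K_b\|(\tmu(E)\tmu(\iota E))^{1/2}$ respectively, so they are measures. Take $k_b=d\lambda/d\tmu$. Formula \eqref{struct} extends from indicator functions by linearity and uniform approximation. The last assertions follow from the corresponding properties of $K_b$.
\end{proof}

\subsection{Measures and partial differential equations}

\begin{proposition}\label{p:transport}
Let $(\kappa^0,g^0)$ be admissible. Above a chart there are a Borel map $F$, with $F\in\mathcal D(x,\xi)$ $\mu$-almost everywhere, and a real measure $\sigma$, with $|\sigma|\leq C\nu$ locally, such that for all $a\in C_c^1$
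\begin{equation}\label{transport}
\int\big(-2\tau\pa_ta+2\xi^\sharp\cdot\pa_xa-F\cdot\pa_\xi a\big)\,d\mu=\int(a-a\circ\iota)\,d\sigma .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{char} and density, it suffices to treat $a=f(y)\pi(\eta)$, where $f\in C_c^\infty$ and the polynomial $\pi$ are real.

\emph{Step 1: the commutator identity.} Let $\zeta\in C_c^\infty$ be equal to $1$ near $\supp f$. Take real $\chi_0,\chi\in C_c^\infty$, with $\chi_0=1$ on a large ball and $\chi=1$ on $\supp\chi_0$. Set $U=\zeta w_n$, $V=fw_n$ and $B=(\pi\chi)(hD)$. Then
\begin{equation}\label{comm}
(BU,Q_nV)-(Q_nU,BV)=\big([G_n^{\alpha\beta},B]hD_\beta U,hD_\alpha V\big).
\end{equation}
Up to $O(h^2)$, the function $Q_nU$ is supported away from $\supp f$. Thus $(Q_nU,BV)=O(h^2)$. Moreover
\[
Q_nV=-ih\big(\pa_\alpha f\,G_n^{\alpha\beta}hD_\beta+hD_\alpha G_n^{\alpha\beta}\pa_\beta f\big)U+O(h^2).
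\]
After division by $ih$, the left-hand side of \eqref{comm} therefore converges to
\begin{equation}\label{lhs}
\int2G^{\alpha\beta}\eta_\beta\,\pa_{y_\alpha}a\,d\tmu=\int(-2\tau\pa_ta+2\xi^\sharp\cdot\pa_xa)\,d\mu .
\end{equation}

On the right-hand side of \eqref{comm}, we use \eqref{schur} and \eqref{loc}. At the cost of an error $o(h)$, we replace $G_n$ by $G$ and apply $\chi_0(hD)$ to $hD_\beta U$ and to $hD_\alpha V$. Then $B$ acts as $\pi(hD)$. Write
\[
\pi(\eta)-\pi(\eta')=\sum_{l=0}^d(\eta_l-\eta_l')\pi_l(\eta,\eta'),\qquad\pi_l(\eta,\eta')=\int_0^1\pa_l\pi(s\eta+(1-s)\eta')\,ds,
\]
and expand $\pi_l=\sum c^l_{\gamma\delta}\eta^\gamma\eta'^\delta$. Since $[c,hD_l]=ih\pa_lc$ for $c$ Lipschitz, functions $u,v\in L^2$ with compactly supported Fourier transforms satisfy
\[
(c\,\pi(hD)u,v)-(cu,\pi(hD)v)=ih\sum c^l_{\gamma\delta}\big(\pa_lc\,(hD)^\gamma u,(hD)^\delta v\big).
\]
We take $c=G^{\alpha\beta}$, for which the term $l=0$ vanishes. Let $k_l^{\alpha\beta}$ and $\sigma_l^{\alpha\beta}$ be associated with $b=\pa_lG^{\alpha\beta}$ by Lemma~\ref{l:struct}. By \eqref{Kloc} and \eqref{struct}, the quantity \eqref{lhs} equals
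\begin{equation}\label{rhs}
\sum_{l=1}^d\int k_l^{\alpha\beta}\eta_\alpha\eta_\beta\,\pa_{\xi_l}a\,d\tmu
+\sum_{l=1}^d\int f\,\eta_\beta(\iota\eta)_\alpha\,\pi_l(\eta,\iota\eta)\,d\sigma_l^{\alpha\beta}.
\end{equation}

\emph{Step 2: the first sum.} Put $\gamma_l^{ij}=k_{\pa_lg^{ij}}$ and $F_l=\gamma_l^{ij}\xi_i\xi_j$. By Lemma~\ref{l:struct} and \eqref{char}, $\mu$-almost everywhere,
\[
k_l^{\alpha\beta}\eta_\alpha\eta_\beta=\rho F_l+k_{\pa_l\rho}\,(|\xi|_x^2-\tau^2)=\rho F_l .
\]
If an affine function of the array $(\pa_lg^{ij})$ is nonnegative almost everywhere on a ball, then the same affine function of $\gamma$ is nonnegative $\mu$-almost everywhere above that ball. Using countably many balls and affine functions, we find $\gamma\in\Gamma(x)$, and thus $F\in\mathcal D(x,\xi)$, almost everywhere. The first sum in \eqref{rhs} is $\int F\cdot\pa_\xi a\,d\mu$.

\emph{Step 3: the second sum.} We omit the indices $\alpha,\beta$. For $u,v$ as above, the expression
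\[
(\pa_lG\,hD_mu,v)-(\pa_lG\,u,hD_mv)
\]
is $ih$ times the distribution $\pa_m\pa_lG$ tested on $u\bar v$. It is thus symmetric in $l,m\in\{1,\dots,d\}$. By \eqref{Kloc} and \eqref{struct}, so is its limit $2\int\xi_m\varphi(\bar\psi\circ\iota)\,d\sigma_l$. Hence $\xi_m\sigma_l=\xi_l\sigma_m$. This means that
\[
\sigma_l=\xi_l\sigma_*,\qquad\sigma_*=\Big(\sum_m\xi_m^2\Big)^{-1}\sum_m\xi_m\sigma_m .
\]
As $\eta-\iota\eta=(0,2\xi)$, we have $2\sum_{l\geq1}\xi_l\pi_l(\eta,\iota\eta)=\pi(\eta)-\pi(\iota\eta)$. The second sum in \eqref{rhs} is therefore $\int(a-a\circ\iota)\,d\sigma$ with $\sigma=\frac12\eta_\beta(\iota\eta)_\alpha\sigma_*^{\alpha\beta}$. Taking real parts gives \eqref{transport}.
\end{proof}

\section{Measure support propagation: proof of Theorem~\ref{t:supp}}\label{s:supp}

We first extend \cite[Theorem~1.10]{BDLR} to differential inclusions with a term of order zero. The second half of the proof is the proximal aiming method of \cite[Chapter~4]{CLSW}.

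\begin{proposition}\label{p:viab}
Let $\F$ be a regular set-valued map on an open set $\Omega\subset\R^N$, and let $\nu$ be a nonnegative Radon measure on $\Omega$. Let $X$ and $c$ be locally bounded Borel maps such that $X(z)\in\F(z)$ $\nu$-almost everywhere and
\begin{equation}\label{weak}
\int(X\cdot\nabla\varphi+c\varphi)\,d\nu=0,\qquad\varphi\in C_c^1(\Omega).
\end{equation}
Then each $z_0\in\supp\nu$ lies on a Lipschitz curve $z:(-s_0,s_0)\to\supp\nu$ with $z(0)=z_0$ and $\dot z\in\F(z)$ almost everywhere.
\end{proposition}

\begin{proof}
Let $Z=\supp\nu$. Let $p+e$ be close to $z_0$, and let $p$ be a point of $Z$ nearest to $p+e$. We claim that $e\cdot V\leq0$ for some $V\in\F(p)$. Suppose not, and set $\psi(z)=e\cdot(z-p)-|z-p|^2$. Since $\F$ is regular, there is $\delta>0$ such that $X\cdot\nabla\psi\geq\delta$ almost everywhere near $p$. For $z\in Z$ we have $|z-p-e|\geq|e|$, that is, $\psi(z)\leq-|z-p|^2/2$. On $Z$, the function $(\psi+\eps)_+$ is thus at most $\eps$ and is supported in $\{|z-p|^2\leq2\eps\}$. For small $\eps>0$, the test function $\varphi=(\psi+\eps)_+^2$ then satisfies
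\[
X\cdot\nabla\varphi+c\varphi\geq\delta(\psi+\eps)_+\qquad\nu\text{-almost everywhere}.
\]
The right-hand side has a positive integral because $p\in Z$. This contradicts \eqref{weak} and proves the claim.

Given a step $\vartheta>0$, define $z_{j+1}=z_j+\vartheta V_j$, where $p_j\in Z$ is nearest to $z_j$ and $V_j\in\F(p_j)$ satisfies $(z_j-p_j)\cdot V_j\leq0$. This is possible as long as $j\vartheta\leq s_0$, with $s_0>0$ independent of $\vartheta$. We have
\[
\dist(z_{j+1},Z)^2\leq\dist(z_j,Z)^2+C\vartheta^2,
\]
whence $\dist(z_j,Z)^2\leq Cs_0\vartheta$. As $\vartheta\to0$, a subsequence of the polygonal curves through the $z_j$ converges uniformly to a curve in $Z$. This curve solves the inclusion by the convergence theorem. For $s\leq0$, we argue with $(-X,-c,-\F)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:supp}]
Apply \eqref{transport} to $a=\varphi-\varphi\circ\iota$, and change variables by $\iota$ in the terms that contain $\varphi\circ\iota$. With $\mu'=\iota_*\mu$ and $\nu=\mu+\mu'$, we obtain
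\begin{multline*}
\int2\tau\pa_t\varphi\,d(\mu'-\mu)+\int2\xi^\sharp\cdot\pa_x\varphi\,d\nu-\int\pa_\xi\varphi\cdot\big(F\,d\mu+(F\circ\iota)\,d\mu'\big)\\
=2\int\varphi\,d(\sigma-\iota_*\sigma).
\end{multline*}
We have $|\mu'-\mu|\leq\nu$, and $|\sigma-\iota_*\sigma|\leq C\nu$ locally. Since $\mathcal D$ is even in $\xi$ and has convex values, $F\mu+(F\circ\iota)\mu'=\tilde F\nu$ with $\tilde F\in\mathcal D(x,\xi)$. Replacing $\varphi$ by $\varphi/(2\tau)$, we find that \eqref{weak} holds in $\{\tau>0\}$, in the variables $(t,x,\tau,\xi)$, with
\[
\F=[-1,1]\times\{\xi^\sharp/\tau\}\times\{0\}\times\Big(-\frac1{2\tau}\mathcal D(x,\xi)\Big).
\]
By Proposition~\ref{p:viab}, each point of $\supp\nu$ lies on a local solution of $\dot z\in\F(z)$ contained in $\supp\nu$. The velocities are bounded and, by \eqref{char}, $\supp\nu$ is compact above bounded time intervals. A maximal such solution is therefore defined on $\R$. Along it, $t$ is $1$-Lipschitz, $\tau$ is constant and $|\xi|_x=\tau$. By homogeneity, $(x,\xi/\tau)$ satisfies the conditions of Definition~\ref{d:gcc}. Finally, $\supp\nu$ and $\supp\mu$ have the same projection $S$.
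\end{proof}

\section{Exact controllability: proof of Theorem~\ref{t:main}}\label{s:control}

Fix $\theta\in C^\infty(\R;[0,1])$, positive on $(0,T)$ and zero elsewhere.

\begin{lemma}\label{l:sc}
There exist $\eps_0,h_0,C>0$ such that, if $(\kappa,g)$ is at distance at most $\eps_0$ from $(\kappa^0,g^0)$, if $h\leq h_0$ and if $w^0=\mathbf 1_{[1/2,2]}(h\Lambda)w^0$, then
\[
\|w^0\|_{L^2(\M)}\leq C\|\theta\,e^{\pm it\Lambda}w^0\|_{L^2(\R\times\omega)}.
\]
\end{lemma}

\begin{proof}
By complex conjugation it suffices to consider the sign $+$. If the statement is false, there is a sequence \eqref{seq} with $\theta w_n\to0$ in $L^2(\R\times\omega)$. By \eqref{mass}, the set $S$ of Theorem~\ref{t:supp} does not meet $(0,T)\times\omega$. Again by \eqref{mass}, the marginal of $\mu$ in $t$ is Lebesgue measure. With \eqref{char}, this shows that $S$ contains a point $(T/2,x_0)$. Let $(t(s),x(s))$ be the curve through this point given by Theorem~\ref{t:supp}. For $|s|<T/2$ we have $t(s)\in(0,T)$, and hence $x(s)\notin\omega$. This contradicts the geometric control condition.
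\end{proof}

\emph{High frequencies.} Let $(\kappa,g)$ be as in Lemma~\ref{l:sc}, and let $Pu=0$. Write
\[
w=\pa_tu=e^{it\Lambda}w_++e^{-it\Lambda}w_-,\qquad\E(u)=\|w_+\|^2_{L^2}+\|w_-\|_{L^2}^2,
\]
and set $o=\mathbf 1_{(0,T)\times\omega}\,w$. Choose a real $\psi\in C_c^\infty((1/2,2))$ with $\sum_{j\geq0}\psi(2^{-j}s)^2=1$ for $s\geq1$. Then
\[
\psi(\pm2^{-j}D_t)w=e^{\pm it\Lambda}\psi(2^{-j}\Lambda)w_\pm .
\]
For $s\notin(0,T)$ one has $\theta(t)\leq C_N|t-s|^N$ for every $N$. Considering the kernel of $\psi(\pm2^{-j}D_t)$, we deduce that $\theta\,\psi(\pm2^{-j}D_t)(w-o)$ has norm at most $C_N2^{-jN}\E(u)^{1/2}$ in $L^2(\R\times\omega)$. Lemma~\ref{l:sc} thus gives, for $2^{-j}\leq h_0$,
\begin{equation}\label{dyad}
\|\psi(2^{-j}\Lambda)w_\pm\|_{L^2}\leq C\|\psi(\pm2^{-j}D_t)o\|_{L^2(\LL)}+C_N2^{-jN}\E(u)^{1/2}.
\end{equation}
We square and sum over $j\geq j_0$, with $j_0$ so large that the last term is absorbed. The frequencies $j<j_0$ are bounded by a weaker norm. We obtain
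\begin{equation}\label{weakobs}
\E(u)\leq C\|\pa_tu\|^2_{L^2((0,T)\times\omega)}+C\|(u^0,u^1)\|^2_{L^2\times H^{-1}},
\end{equation}
with $C$ independent of $(\kappa,g)$.

\emph{Invisible solutions.} For the pair $(\kappa^0,g^0)$, let $\mathcal N$ be the space of finite energy solutions with $o=0$. By \eqref{weakobs} and Rellich's theorem, it has finite dimension. By \eqref{dyad}, the data of its elements lie in the domain of every power of $\Lambda$. Hence $\pa_t$ maps $\mathcal N$ to itself. If $\mathcal N\neq\{0\}$, it thus contains a nonzero solution $e^{\lambda t}\phi(x)$. Then $(1-A)\phi=-\lambda^2\phi$, so $\lambda\neq0$ and $\phi=0$ on $\omega$. Now, a solution of a second order elliptic equation with real Lipschitz principal coefficients and bounded lower order coefficients that vanishes on a nonempty open subset of a connected manifold vanishes identically \cite[Section~17.2]{Ho}. Therefore $\mathcal N=\{0\}$.

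\emph{Conclusion.} If Theorem~\ref{t:main} is false, there are $(\kappa_n,g_n)\to(\kappa^0,g^0)$ and corresponding solutions $u_n$ of energy $1$ with $\pa_tu_n\to0$ in $L^2((0,T)\times\omega)$. A subsequence converges weakly, together with its initial data, to a solution for $(\kappa^0,g^0)$. This limit lies in $\mathcal N$, so it is zero. The data of this subsequence then converge strongly to $0$ in $L^2\times H^{-1}$, which contradicts \eqref{weakobs}. \qed

\section{Lack of observability: proof of Theorem~\ref{t:counter} and Proposition~\ref{p:nonunif}}\label{s:counter}

In this section $(x,y)$ denotes a point of the plane. We couple a horizontal wave and a vertical wave through the system \eqref{takagi} below, which is a form of the two-beam equations of X-ray diffraction \cite{Ta}. The point is to solve it with amplitudes whose supports contain no straight line.

\subsection{A periodic network}
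Let $\mathcal G=\{(m,n)\in\Z^2;\ m+n\in4\Z\}$. Consider the union of the translates by $\mathcal G$ of the segments $[0,3]\times\{0\}$ and $\{2\}\times[0,3]$. This is a herringbone pattern, in which each segment begins and ends in the interior of a perpendicular one. Let $\mathsf N$ be its closed $1/8$-neighborhood for the sup norm. We identify $\mathsf N$ with its image in $\T^2$.

\begin{lemma}\label{l:line}
The set $\mathsf N$ contains no straight line.
\end{lemma}

\begin{proof}
The squares $(1/8,7/8)^2+\Z^2$ do not meet $\mathsf N$. A line of slope $s$ with $0<|s|\leq1$ has a point with $y\in\frac12+\Z$. Moving along the line so that $x$ changes by at most $1/4$, one enters one of these squares. Steeper nonvertical lines are treated by exchanging $x$ and $y$. On a horizontal line, let $n$ be an integer nearest to $y$. Then the point with $x+n=7/2$ is not in $\mathsf N$. On a vertical line, let $m$ be an integer nearest to $x$ and take $y+m=3/2$.
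\end{proof}

\begin{lemma}\label{l:amp}
There exist real functions $a,b,W\in C^\infty(\T^2)$, with $a$ and $b$ supported in $\mathsf N$ and not identically zero, such that
\begin{equation}\label{takagi}
\pa_xa=Wb,\qquad\pa_yb=-Wa .
\end{equation}
\end{lemma}

\begin{proof}
Take $\vartheta\in C_c^\infty((-1/8,1/8))$ with $\vartheta\geq0$, $\int\vartheta^2=1$ and $\vartheta>0$ on $[-1/16,1/16]$. Take $\alpha$ smooth and nondecreasing, equal to $0$ for $s\leq-1/16$ and to $\pi/2$ for $s\geq1/16$. Set $U(s)=\int_{-\infty}^s\vartheta^2$, $V=\sin^2\alpha$, and
\[
J(x,y)=U'(y)\big(V(x)-V(x-3)\big)+V'(y)\big(U(x-1)-U(x-2)\big)\geq0 .
\]
The function $\sqrt J$ is smooth. Indeed, it equals $\vartheta(y)\sin\alpha(x)$ for $x<1/2$ and $\vartheta(y)\cos\alpha(x-3)$ for $x>5/2$. For $1/4<x<11/4$, it equals $\vartheta(y)$ if $y\notin\supp V'$, and it is positive if $y\in\supp V'$. Define
\[
a(x,y)=\sum_{(m,n)\in\mathcal G}\sqrt J(x-m,y-n),\qquad b(x,y)=\sum_{(m,n)\in\mathcal G}\sqrt J(y-n,x-m-2).
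\]
In each sum the terms have disjoint supports, contained in $\mathsf N$. For $j\in\Z/4\Z$, put
\[
S_j=\sum_{m+n\equiv j}V'(x-m)U'(y-n),\qquad T_j=\sum_{m+n\equiv j}U'(x-m)V'(y-n).
\]
Differentiation gives
\[
\pa_x(a^2)=S_0-S_3+T_1-T_2=-\pa_y(b^2).
\]
The lattice points with $m+n\equiv0$ or $3$ are interior to vertical segments. On the support of the corresponding term of $S_0$ or $S_3$, we thus have $b^2\geq U'(x-m)>0$. Likewise $a^2\geq U'(y-n)>0$ on the supports of the terms of $T_1$ and $T_2$. Outside all these supports, $\pa_xa=\pa_yb=0$. Consequently
\[
W=\frac{b\,\pa_xa-a\,\pa_yb}{a^2+b^2},
\]
extended by $0$, is smooth. The identity $a\pa_xa+b\pa_yb=0$ then gives \eqref{takagi}.
\end{proof}

\subsection{Quasimodes in two dimensions}
For $h^{-1}\in\frac\pi2\mathbb N$, define on $\T^2$
\begin{align*}
\psi_h&=4hW\sin\big((x-y)/h\big),\qquad e_h=ae^{i(2x-y)/h}-be^{i(2y-x)/h},\\
v_h&=ae^{ix/h}+be^{iy/h}+\tfrac{ih}2We_h .
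\end{align*}
Then $\psi_h=O(h)$ and $\nabla\psi_h=O(1)$. The function $v_h$ is supported in $\mathsf N$, and $\|v_h\|_{L^2}^2\to\int(a^2+b^2)>0$. Up to uniformly bounded terms,
\begin{align*}
(\Delta+h^{-2})v_h&=\frac{2i}h\big(\pa_xa\,e^{ix/h}+\pa_yb\,e^{iy/h}-We_h\big),\\
\nabla\psi_h\cdot\nabla v_h&=\frac{4i}hW\cos\big((x-y)/h\big)\big(ae^{ix/h}-be^{iy/h}\big)\\
&=\frac{2i}hW\big(-be^{ix/h}+ae^{iy/h}+e_h\big).
\end{align*}
By \eqref{takagi}, these two expressions cancel, and we get
\begin{equation}\label{qm}
(\Delta+\nabla\psi_h\cdot\nabla+h^{-2})v_h=O(1)\quad\text{in }L^\infty(\T^2).
\end{equation}

Such functions obstruct observability in the following way. Suppose that $h_n\to0$ and that $\phi_n\neq0$ vanishes on $\omega$ and satisfies
\begin{equation}\label{crit}
\|(A+h_n^{-2})\phi_n\|_{L^2}=o(h_n^{-1})\|\phi_n\|_{L^2},
\end{equation}
where $A$ may depend on $n$. Let $\lambda_n=(1+h_n^{-2})^{1/2}$ and $\tilde u_n=e^{i\lambda_nt}\phi_n/(\lambda_n\|\phi_n\|_{L^2})$. Then $P\tilde u_n\to0$ in $L^\infty(\R;L^2)$. By Duhamel's formula, the exact solution $u_n$ with the same initial data differs from $\tilde u_n$ by $o(1)$ in the energy norm on $[0,T]$. Thus $\E(u_n)\geq1/2$, while $\pa_tu_n\to0$ in $L^2((0,T)\times\omega)$.

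\begin{proof}[Proof of Proposition~\ref{p:nonunif}]
Take $\omega=\T^2\setminus\mathsf N$. By Lemma~\ref{l:line} and compactness, it fulfills the geometric control condition in some time $T_0$. The densities $\kappa_n=\exp\psi_{h_n}$, with $h_n=2/(\pi n)$, have the stated bounds and limits. By \eqref{qm}, the functions $\phi_n=v_{h_n}$ satisfy \eqref{crit}.
\end{proof}

\subsection{Stacking the layers}

\begin{proof}[Proof of Theorem~\ref{t:counter}]
Write the points of $\T^d$ as $(x,y,z)$ with $z\in\T^{d-2}$. For $n\geq1$ set $\delta_n=4^{-n}$, $z_n=(2\delta_n,0,\dots,0)$ and $h_n=2\delta_n^3/\pi$. The balls $B(z_n,\delta_n)$ are disjoint. Take real $\zeta,\tilde\zeta\in C_c^\infty(B(0,1))$, with $\zeta\neq0$ and $\tilde\zeta=1$ near $\supp\zeta$, and put
\[
\psi=\sum_{n\geq1}\psi_{h_n}(x,y)\,\tilde\zeta\Big(\frac{z-z_n}{\delta_n}\Big),\qquad\phi_n=v_{h_n}(x,y)\,\zeta\Big(\frac{z-z_n}{\delta_n}\Big).
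\]
Off $\{z=0\}$, the function $\psi$ is smooth with bounded gradient, and $|\psi|\leq C|z|^3$. It is thus Lipschitz and everywhere differentiable. We take either of the pairs
\[
\big(e^\psi,\ dx^2+dy^2+dz^2\big),\qquad\big(1,\ dx^2+dy^2+e^{2\psi/(d-2)}dz^2\big).
\]
In both cases $\rho=e^\psi$. Near $\supp\phi_n$ the function $\psi$ does not depend on $z$, and there
\[
A=\Delta_{x,y}+\nabla\psi_{h_n}\cdot\nabla_{x,y}+c\,\Delta_z
\]
with $c$ bounded. By \eqref{qm}, $\|(A+h_n^{-2})\phi_n\|_{L^2}\leq C\delta_n^{-2}\|\phi_n\|_{L^2}$. Since $h_n\delta_n^{-2}\to0$, this is \eqref{crit}.

It remains to choose $\omega$. We claim that, for some $r>0$ and $T_0>0$, no Filippov geodesic defined on $[0,T_0]$ stays in $\mathsf N\times\{|z|\leq r\}$. Otherwise, compactness and the convergence theorem would give a Filippov geodesic defined on $\R$ and contained in $\mathsf N\times\{0\}$. Along it $\dot z=0$, so the $z$-component of $\xi$ vanishes. The $(x,y)$ block of the dual metric is constant, hence $\mathcal D=\{0\}$ along this curve. The curve is then a straight line, which Lemma~\ref{l:line} excludes. This proves the claim.

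Let $\omega$ be the complement of $\mathsf N\times\{|z|\leq r\}$. Then $(\omega,T_0)$ fulfills the geometric control condition. For large $n$ the function $\phi_n$ vanishes on $\omega$, so \eqref{obs} fails for every $T>0$.
\end{proof}

\end{document}
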